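\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\newcommand{\I}{{\mathbf 1}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BU}{{\mathbb U}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cX}{{\mathcal X}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title{On the absence of phase transitions in a field\\
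for weakly perturbed Ising ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We add to the Ising ferromagnet an arbitrary small, exponentially decaying,
spin-flip symmetric many-body interaction, and prove that the Gibbs
distribution remains unique at every temperature and in every non-zero field.
The admissible size of the perturbation depends on neither the temperature nor
the field, so that the critical region is included. The proof rests on a
Lee--Yang theorem for a sector and on a random connection representation of
the perturbed model.
\end{abstract}

\section{Introduction}\label{sintro}

Let $G=(V,E)$ be a countable graph whose degrees are at most $\Delta\ge2$, the
main example being $\Z^d$. Write $B(A,r)$ for the set of vertices within graph
distance $r$ of $A\subset V$, and $\cX$ for the system of finite, non-empty,
connected subsets of $V$. An \emph{interaction} is a family
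$\Phi=(\Phi_X)_{X\in\cX}$ of functions $\Phi_X\colon\{-1,1\}^X\to\R$. It is
\emph{even} if $\Phi_X(-\sigma)=\Phi_X(\sigma)$ for all $X$ and $\sigma$. We
measure its size by
\begin{align*}
\|\Phi\|_\kappa:=\sup_{x\in V}\sum_{X\ni x}e^{\kappa|X|}\,\|\Phi_X\|_\infty,
\qquad\kappa\ge0.
\end{align*}
Given an inverse temperature $\beta>0$ and a field $h\in\R$, we consider the
spin system with formal Boltzmann weight
\begin{align}\label{eweight}
\exp\bigg(\beta\sum_{xy\in E}\sigma_x\sigma_y
+\beta\sum_{X\in\cX}\Phi_X(\sigma)+h\sum_{x\in V}\sigma_x\bigg),
\qquad\sigma\in\{-1,1\}^V.
\end{align}
Let $\mu_\Lambda^\tau$ be the associated distribution in a finite set
$\Lambda$ with boundary condition $\tau$, and let $\cG(\Phi,\beta,h)$ be the
set of Gibbs distributions; see Subsection \ref{subGibbs}.

For $\Phi=0$ this is the Ising ferromagnet. On $\Z^d$ it has no phase
transition in a non-zero field: the pressure is analytic \cite{LeeYang52} and
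the Gibbs distribution is unique \cite{LebML72}. Universality predicts that
this survives every small even perturbation. The classical proofs, however,
use the Lee--Yang theorem and monotonicity. Ruelle \cite{Ruelle10} showed that
only ferromagnetic pair interactions have the Lee--Yang property at all
temperatures, and an arbitrarily weak antiferromagnetic second-neighbour
coupling destroys monotonicity. Expansions replace these tools at high and at
low temperature. The difficulty lies near the critical point, where the
correlation length diverges and no fixed perturbation is small compared with
its inverse. To our knowledge it has been open whether a weak even
perturbation can create a transition at $h\ne0$ in this region.

Our main result shows that it cannot. We say that $G$ has
\emph{subexponential growth} if $\gamma(r):=\sup_{x\in V}|B(\{x\},r)|$
satisfies $r^{-1}\log\gamma(r)\to0$. From now on $\kappa$ is the constant
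defined in \eqref{econst}. It depends only on $\Delta$.

\begin{theorem}\label{t1}
Suppose that $G$ has subexponential growth and that $\Phi$ is even with
$\|\Phi\|_\kappa\le1$. Then
\begin{align*}
|\cG(\Phi,\beta,h)|=1\qquad\text{for all $\beta>0$ and $h\ne0$.}
\end{align*}
Moreover, there are $c,C>0$, depending only on $G$, $\beta$ and $h$, such that
\begin{align}\label{emix}
\big|\mu_\Lambda^\tau(F)-\mu_\Lambda^{\tau'}(F)\big|\le C^{|A|}e^{-cr}
\end{align}
for all finite $\Lambda$, all $\tau,\tau'$, all $r\in\N$, all $A$ with
$B(A,r)\subset\Lambda$, and all events $F$ determined by the spins in $A$.
\end{theorem}

No condition is imposed on the signs in $\Phi$, and $\Phi$ need not be
translation invariant. Every bounded even interaction of finite range
satisfies the hypothesis after multiplication by a small constant.

The second result replaces the Lee--Yang theorem and needs no growth
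condition. For finite $\Lambda\subset V$ and $\mathbf h\in\C^\Lambda$ let
\begin{align*}
Z_\Lambda(\beta,\mathbf h):=\sum_{\sigma\in\{-1,1\}^\Lambda}
\exp\bigg(\beta\sum_{xy\in E(\Lambda)}\sigma_x\sigma_y
+\beta\sum_{X\subset\Lambda}\Phi_X(\sigma)+\sum_{x\in\Lambda}h_x\sigma_x\bigg),
\end{align*}
where $E(\Lambda)$ is the set of edges contained in $\Lambda$. For a constant
field we write $Z_\Lambda(\beta,h)$.

\begin{theorem}\label{t2}
Suppose that $\Phi$ is even with $\|\Phi\|_\kappa\le1$. Then
$Z_\Lambda(\beta,\mathbf h)\ne0$ for all finite $\Lambda$, all $\beta>0$ and
all $\mathbf h$ such that $|\im h_x|\le\re h_x$ for each $x\in\Lambda$.
\end{theorem}

By Ruelle's result, the sector cannot be enlarged to the half-plane for all
$\beta$, unless the total interaction is a ferromagnetic pair interaction. The
proof of Theorem \ref{t2} also gives joint analyticity of the pressure.

\begin{corollary}\label{c1}
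Let $\Phi$ be as in Theorem \ref{t2}, and let $\Lambda_1,\Lambda_2,\dots$ be
finite sets such that
$P(\beta,h):=\lim_{k\to\infty}|\Lambda_k|^{-1}\log Z_{\Lambda_k}(\beta,h)$
exists for all $\beta>0$ and $h\in\R$. Then $P$ is real analytic on
$\{\beta>0,\ h\ne0\}$.
\end{corollary}

For a translation invariant $\Phi$ on $\Z^d$ the limit exists along cubes, and
it is the usual pressure.

Earlier results on perturbed Ising models concern restricted temperatures or
special interactions. At high temperature Dobrushin's criterion applies
\cite{Georgii11}. At low temperature Biskup, Borgs, Chayes and Koteck\'y
\cite{BBCK04} derived a local Lee--Yang theorem from Pirogov--Sinai theory;
see also \cite{Usuki21} for long-range perturbations in these two regimes. The
closest work is that of Lebowitz and Ruelle \cite{LebRue11}, who excluded
transitions at $h\ne0$ for a particular class of four-spin interactions. Like
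them, we use a Lee--Yang argument only below some temperature and treat high
temperatures separately. Renormalization results at criticality, such as
\cite{GGM12} and the recent \cite{OpenAI26}, deal with the planar model in
zero field. For $\Phi=0$, exponential decay of the boundary influence is known
\cite{SchShl95,Ott20}, by proofs that use monotonicity.

For perturbations of finite range there is a second route to zero-freeness,
through the description of Lee--Yang polynomials in \cite{Ruelle10}. We have
not seen it recorded and give it in Proposition \ref{pcircle}. It assigns a
fixed share of the coupling to every term, and so does not reach the
interactions of Theorem \ref{t2}. Nor does zero-freeness by itself control
arbitrary boundary conditions, as Theorem \ref{t1} requires.

Our proofs have two ingredients. The first is the method of Dunlop
\cite{Dunlop77,Dunlop79}, who obtained zero-free sectors for ferromagnets from
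the positive definiteness of a duplicated system. We show that this positivity
is stable, uniformly in the volume. The second is a representation of the
perturbed model by random connections, which extends the coupling of Edwards
and Sokal \cite{EdwSok88}. As in disagreement percolation \cite{BergMaes94},
we explore a cluster attached to the boundary, and we show that in a positive
field it stays away from the bulk. The representation is designed so that the
unexplored system again satisfies Dunlop's positivity. Analytic continuation
from infinite field, in the manner of Penrose and Lebowitz \cite{PenLeb74},
then takes the place of monotonicity. Both ingredients come from expansions
around signed product measures. These converge even at the critical point,
because their small parameter is $\Phi$ and the edge variables are treated as
independent.

\section{Preliminaries}\label{sprelim}

This section fixes the notation and provides two tools, a non-vanishing
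criterion and the duplicated variables.

\subsection{Gibbs distributions and constants}\label{subGibbs}

For finite $\Lambda\subset V$ and $\tau\in\{-1,1\}^V$, the distribution
$\mu_\Lambda^\tau$ is concentrated on the configurations that agree with
$\tau$ outside $\Lambda$. It is proportional to \eqref{eweight}, with each sum
restricted to the terms that meet $\Lambda$. A probability measure $\mu$
belongs to $\cG(\Phi,\beta,h)$ if
$\mu=\int\mu_\Lambda^\tau\,\mathrm d\mu(\tau)$ for all finite $\Lambda$. This
set is non-empty by compactness \cite{Georgii11}.

We use the constants
\begin{align}\label{econst}
\beta_0:=\frac1{300\Delta},\quad K:=\coth^2\beta_0,\quad p:=\frac1{8\Delta},
\quad\kappa_0:=\log\frac{18K}{p},\quad\kappa:=\kappa_0+1.
\end{align}
Throughout Sections \ref{szero} and \ref{sunique}, $\Phi$ is even and
$\|\Phi\|_\kappa\le1$. An even function of one spin is constant, so we may
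assume $\Phi_X=0$ for $|X|=1$. For each $X\in\cX$ we fix a root $o_X\in X$ and
the edge set $T_X$ of a spanning tree of $X$. We also fix an orientation of
the edges.

If $\beta\ge\beta_0$, we put $n:=\lfloor\beta/\beta_0\rfloor$ and
$b:=\beta/n\in[\beta_0,2\beta_0)$, and define
\begin{align}\label{ew}
w_D(\sigma):=\exp\bigg(b\sum_{xy\in E(D)}\sigma_x\sigma_y
+b\sum_{X\subset D}\Phi_X(\sigma)\bigg),\qquad D\subset V\text{ finite}.
\end{align}
The zero-field weight on $D$ is then $w_D^n$. We call its $n$ factors
\emph{layers}. Working with layers is what makes our smallness condition
uniform in $\beta$.

\subsection{Complex product measures}\label{subprod}

Let $I$ be a finite set. For $i\in I$ let $\rho_i$ be a complex measure on a
finite set, with total mass $1$ and total variation at most $K_i$. Let $\rho$
be their product. Let $(f_\alpha)$ be a finite family of complex functions on
the product space, where $f_\alpha$ depends only on the coordinates in a
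non-empty set $I_\alpha\subset I$. Put
$\Xi:=\int\exp(\sum_\alpha f_\alpha)\,\mathrm d\rho$.

\begin{lemma}\label{lexp}
Assume that
\begin{align}\label{esmall}
\sum_{\alpha:\,i\in I_\alpha}\|f_\alpha\|_\infty\prod_{j\in I_\alpha}(3K_j)
\le\frac14,\qquad i\in I.
\end{align}
\begin{enumerate}
\item[\rm(i)] We have $\Xi\ne0$.
\item[\rm(ii)] If $\int\exp(s\sum_\alpha f_\alpha)\,\mathrm d\rho$ is real for
all $s\in[0,1]$, then $\Xi>0$.
\item[\rm(iii)] If a single $\rho_i$ is replaced by another complex measure
with total mass $1$ and total variation at most $K_i$, then $|\Xi|$ is
multiplied by a factor in $[1/3,3]$.
\end{enumerate}
\end{lemma}

This is a standard polymer estimate, going back to \cite{GruKun71}. A proof is
given in Appendix \ref{sappendix}.

\subsection{Duplicated variables}\label{subdup}

Let $\BU:=\{1,\mathrm i,-1,-\mathrm i\}$. Following Dunlop, we identify a pair
of spins $(\sigma_x,\sigma_x')$ with
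\begin{align*}
\psi_x:=\tfrac12(\sigma_x+\sigma_x')+\tfrac{\mathrm i}2(\sigma_x-\sigma_x')\in\BU.
\end{align*}
Complex conjugation of $\psi$ exchanges $\sigma$ and $\sigma'$, and
multiplication by $\mathrm i$ maps $(\sigma,\sigma')$ to $(\sigma',-\sigma)$.
Moreover, for $h\in\C$,
\begin{align}
\sigma_x\sigma_y+\sigma_x'\sigma_y'&=\psi_x\bar\psi_y+\bar\psi_x\psi_y,
\label{edup1}\\
h\sigma_x+\bar h\sigma_x'&=(\re h+\im h)\,\psi_x+(\re h-\im h)\,\bar\psi_x.
\label{edup2}
\end{align}
For finite $D$ and $w\colon\{-1,1\}^D\to\C$, define
$w^\sharp(\psi):=w(\sigma)\overline{w(\sigma')}$. We write $w\in\cP$ if, in
the Fourier expansion
\begin{align*}
w^\sharp(\psi)=\sum_{k\in(\Z/4\Z)^D}c_k\prod_{x\in D}\psi_x^{k_x},
\end{align*}
all $c_k$ are non-negative and $c_0>0$. This property is not affected by
adding variables on which $w$ does not depend.

\begin{lemma}\label{lcone}
The class $\cP$ is closed under products. It contains the functions
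$\I\{\sigma_x=1\}$ and $\I\{\sigma_x=\sigma_y\}$, and it contains
$e^{h\sigma_x}$ whenever $|\im h|\le\re h$. Each $w\in\cP$ satisfies
$\sum_\sigma w(\sigma)\ne0$.
\end{lemma}
\begin{proof}
The first claim follows from $(uw)^\sharp=u^\sharp w^\sharp$. The two
indicators are mapped to $\frac14\sum_{k=0}^3\psi_x^k$ and
$\frac14\sum_{k=0}^3(\psi_x\bar\psi_y)^k$. For $e^{h\sigma_x}$ use
\eqref{edup2} and the exponential series. Finally,
$|\sum_\sigma w(\sigma)|^2=\sum_\psi w^\sharp(\psi)=4^{|D|}c_0$.
\end{proof}

For $s>0$, the function $g_s(\xi):=\exp(s(\xi+\bar\xi))$ on $\BU$ has the
Fourier coefficients
\begin{align}\label{efourier}
\hat g_s(0)=\cosh^2s,\qquad\hat g_s(\pm1)=\sinh s\cosh s,\qquad
\hat g_s(2)=\sinh^2s.
\end{align}
All four are strictly positive. This is the source of the stability proved in
the next section.

\section{Proof of Theorem \ref{t2}}\label{szero}

Besides $\Phi$ we need a second, much smaller perturbation $W$. By a
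\emph{complex interaction} we mean a family of functions
$W_X\colon\{-1,1\}^X\to\C$, $X\in\cX$, which need not be even. For $h>0$ put
$\delta(h):=\frac1{48}\tanh^2h$.

\begin{lemma}\label{lpos}
Let $\beta\ge\beta_0$ and let $D\subset V$ be finite. Then $w_D\in\cP$. If
$h>0$ and $W$ is a complex interaction with $\|W\|_{\kappa_0}\le\delta(h)$,
then also
\begin{align}\label{ewW}
w_D(\sigma)\exp\bigg(h\sum_{x\in D}\sigma_x+\sum_{X\subset D}W_X(\sigma)\bigg)
\in\cP.
\end{align}
\end{lemma}
\begin{proof}
We begin with \eqref{ewW}. A configuration $\psi\in\BU^X$ corresponds
bijectively to the root value $\psi_{o_X}$ together with the edge variables
$\psi_x\bar\psi_y$, $xy\in T_X$. Hence there are functions $\varphi_X$ and
$\chi_X$ such that
\begin{align*}
\Phi_X(\sigma)+\Phi_X(\sigma')
&=\varphi_X\big((\psi_x\bar\psi_y)_{xy\in T_X}\big),\\
W_X(\sigma)+\overline{W_X(\sigma')}
&=\chi_X\big(\psi_{o_X},(\psi_x\bar\psi_y)_{xy\in T_X}\big).
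\end{align*}
The root does not appear in the first line. Indeed, as $\Phi_X$ is even, the
left-hand side is invariant under $\psi\mapsto\mathrm i\psi$. We have
$\|\varphi_X\|_\infty\le2\|\Phi_X\|_\infty$ and
$\|\chi_X\|_\infty\le2\|W_X\|_\infty$. Conjugating all arguments of
$\varphi_X$ or $\chi_X$ conjugates the value.

We now let the edge variables vary freely. For $\xi\in\BU^{E(D)}$ and
$\zeta\in\BU^D$ put
\begin{align*}
H(\xi,\zeta):=\prod_{e\in E(D)}g_b(\xi_e)\prod_{x\in D}g_h(\zeta_x)\,
\exp\bigg(\sum_{X\subset D}
\Big(b\varphi_X(\xi_{T_X})+\chi_X(\zeta_{o_X},\xi_{T_X})\Big)\bigg).
\end{align*}
Let $w$ be the function in \eqref{ewW}. By \eqref{edup1} and \eqref{edup2},
$w^\sharp$ arises from $H$ by substituting $\xi_{xy}=\psi_x\bar\psi_y$ and
$\zeta_x=\psi_x$. This substitution maps characters to characters. It
therefore suffices to show that every Fourier coefficient of $H$ is strictly
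positive.

Fix $k\in(\Z/4\Z)^{E(D)}$ and $l\in(\Z/4\Z)^D$, and define complex measures on
$\BU$ by
\begin{align*}
\rho_e(\{\xi\}):=\frac{g_b(\xi)\,\xi^{-k_e}}{4\hat g_b(k_e)},\qquad
\rho_x(\{\zeta\}):=\frac{g_h(\zeta)\,\zeta^{-l_x}}{4\hat g_h(l_x)}.
\end{align*}
They have total mass $1$. By \eqref{efourier}, their total variations are at
most $\coth^2b\le K$ and $\coth^2h$, respectively. The coefficient of $H$ at
$(k,l)$ equals
\begin{align}\label{ecoeff}
\prod_{e}\hat g_b(k_e)\prod_x\hat g_h(l_x)
\int\exp\bigg(\sum_{X\subset D}(b\varphi_X+\chi_X)\bigg)\mathrm d\rho.
\end{align}
Apply Lemma \ref{lexp} with $I=E(D)\cup D$. All terms involving a given index
come from sets $X$ that contain one fixed vertex. Since $3K\le e^{\kappa_0}$,
the left-hand side of \eqref{esmall} is at most
\begin{align*}
2b\,\|\Phi\|_{\kappa_0}+6\coth^2h\,\|W\|_{\kappa_0}\le\tfrac18+\tfrac18.
\end{align*}
Conjugating all variables conjugates both the integrand and the measure. So
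the integral in \eqref{ecoeff} is real, and it stays real if the exponent is
multiplied by $s\in[0,1]$. By Lemma \ref{lexp}(ii) it is positive.

The same argument without $\zeta$ and $\chi_X$ shows that $w_D\in\cP$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
If $\beta\ge\beta_0$, then $Z_\Lambda(\beta,\mathbf h)$ is the sum over
$\sigma$ of $w_\Lambda(\sigma)^n\prod_xe^{h_x\sigma_x}$. This function belongs
to $\cP$ by Lemmas \ref{lcone} and \ref{lpos}, so its sum is not zero.

Let $\beta<\beta_0$. If $h_x=s+\mathrm it$ with $|t|\le s$, then
\begin{align*}
|\cosh h_x|^2=\cosh^2s-\sin^2t\ge\cosh^2s-s^2\ge\tfrac12\cosh^2s.
\end{align*}
Hence $\rho_x(\{\sigma\}):=e^{h_x\sigma}/(2\cosh h_x)$ defines a complex
measure on $\{-1,1\}$ with total mass $1$ and total variation at most $2$. We
apply Lemma \ref{lexp}(i) with $I=\Lambda$ to the functions
$\beta\sigma_x\sigma_y$ and $\beta\Phi_X$. Since $6\le e^{\kappa_0}$, the
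left-hand side of \eqref{esmall} is at most
\begin{align}\label{ehigh}
\beta(36\Delta+1)\le\tfrac18,
\end{align}
and the assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
By symmetry it suffices to work near a point with $\beta>0$ and $h>0$. The
partition function at $(\beta,h)$ remains non-zero if we add to the exponent a
complex interaction $W$ with $\|W\|_{\kappa_0}\le\delta(h)$. For
$\beta\ge\beta_0$ this follows by applying \eqref{ewW} to one layer. For
$\beta<\beta_0$ it follows from \eqref{ehigh}, since $\delta(h)\le1/8$.

Passing from $(\beta,h)$ to complex parameters $(\beta',h')$ amounts to adding
such a $W$, with
\begin{align*}
\|W\|_{\kappa_0}\le|\beta'-\beta|(\Delta e^{2\kappa_0}+1)+|h'-h|e^{\kappa_0}.
\end{align*}
So there is a polydisc around $(\beta,h)$ on which none of the $Z_{\Lambda_k}$
vanishes. On it the roots $Z_{\Lambda_k}^{1/|\Lambda_k|}$, chosen positive at
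real points, are holomorphic and uniformly bounded. They converge to $e^P$ at
real points. By Vitali's theorem $e^P$ extends holomorphically to the
polydisc, so $P$ is real analytic near $(\beta,h)$.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{sunique}

By symmetry we assume $h>0$. Until the final proof we also assume
$\beta\ge\beta_0$. We first represent one layer by random connections. Next we
show that the cluster which carries the negative part of the boundary
condition stays near the boundary. Finally we compare the systems that remain
after this cluster has been explored.

For an edge set $\omega$ let $\I_\omega(\sigma)$ be the indicator that
$\sigma_x=\sigma_y$ for all $xy\in\omega$. The representation uses, besides
$\omega$, a sparse set $S$ of vertices on which the perturbation is switched
on. The purpose of $S$ is to give the Markov property (iii) below, although
$\Phi$ may have infinite range. Put $a:=e^{2b}-1\in(0,1]$.

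\begin{lemma}\label{lrep}
There are numbers $q_D(S,\omega)>0$, defined for finite $D\subset V$,
$S\subset D$ and $\omega\subset E(D)$, with the following properties.
\begin{enumerate}
\item[\rm(i)] For all $\sigma\in\{-1,1\}^D$ we have
$\sum_{S,\omega}q_D(S,\omega)\I_\omega(\sigma)=e^{b|E(D)|}w_D(\sigma)$.
\item[\rm(ii)] For $x\in D\setminus S$ and $e\in E(D)\setminus\omega$,
\begin{align*}
q_D(S\cup\{x\},\omega)\le\frac{q_D(S,\omega)}{2\Delta},\qquad
q_D(S,\omega\cup\{e\})\le3\,q_D(S,\omega).
\end{align*}
\item[\rm(iii)] Let $U\subset N\subset D$, and suppose that no vertex of $U$ is
adjacent to $D':=D\setminus N$. Then, for all $S$ with $S\cap N=U$, the ratio
\begin{align*}
\frac{q_D(S,\omega)}{q_{D'}(S\cap D',\,\omega\cap E(D'))}
\end{align*}
depends on $(S,\omega)$ only through $U$ and $\omega\setminus E(D')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\eta_{xy}:=\I\{\sigma_x=\sigma_y\}$. Since $\Phi_X$ is even, we can write
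$\Phi_X(\sigma)=\tilde\Phi_X((\eta_e)_{e\in T_X})$ for a real function
$\tilde\Phi_X$ on $\{0,1\}^{T_X}$ with the same supremum norm. Given
$(S,\omega)$, define signed measures on $\{0,1\}$ by
\begin{align*}
\rho_x&:=\begin{cases}p^{-1}\delta_1+(1-p^{-1})\delta_0,&x\in S,\\
\delta_0,&x\notin S,\end{cases}&
\rho_e&:=\begin{cases}(1+a^{-1})\delta_1-a^{-1}\delta_0,&e\in\omega,\\
\delta_0,&e\notin\omega,\end{cases}
\end{align*}
where $\delta_0,\delta_1$ are Dirac measures. Each has total mass $1$. Their
total variations are at most $2/p$ and $1+2/a=\coth b\le K$, respectively. Set
\begin{align*}
\Xi_D(S,\omega)&:=\int\exp\bigg(b\sum_{X\subset D}
\tilde\Phi_X(u_{T_X})\prod_{x\in X}t_x\bigg)
\prod_{x\in D}\mathrm d\rho_x(t_x)\prod_{e\in E(D)}\mathrm d\rho_e(u_e),\\
q_D(S,\omega)&:=p^{|S|}(1-p)^{|D\setminus S|}\,a^{|\omega|}\,\Xi_D(S,\omega).
\end{align*}
Condition \eqref{esmall} holds, because $(6/p)(3K)=e^{\kappa_0}$ and
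$b\|\Phi\|_{\kappa_0}\le1/4$. All data are real, so $\Xi_D(S,\omega)>0$ by
Lemma \ref{lexp}(ii). Assertion (ii) follows from Lemma \ref{lexp}(iii), since
$3p/(1-p)\le1/(2\Delta)$ and $a\le1$.

For (i) we carry out the sums over $S$ and $\omega$ inside the product
measure. At a vertex we obtain
\begin{align*}
(1-p)\delta_0+p\big(p^{-1}\delta_1+(1-p^{-1})\delta_0\big)=\delta_1,
\end{align*}
and at an edge
\begin{align*}
\delta_0+a\eta_e\big((1+a^{-1})\delta_1-a^{-1}\delta_0\big)
=(1+a\eta_e)\,\delta_{\eta_e}.
\end{align*}
As $1+a\eta_{xy}=e^{b(1+\sigma_x\sigma_y)}$, this proves (i).

For (iii), note that only sets $X\subset S$ contribute to $\Xi_D(S,\omega)$.
Such a set is connected, so it lies either in $U$ or in $S\cap D'$. The two
groups of terms involve disjoint variables. Therefore
\begin{align*}
\Xi_D(S,\omega)=\Xi_U(U,\omega\cap E(U))\,\Xi_{D'}(S\cap D',\omega\cap E(D')),
\end{align*}
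which implies (iii).
\end{proof}

Fix finite sets $\Lambda\subset D$ and a boundary condition $\tau$. Let
$\mu_{\Lambda,D}^\tau$ be the distribution on $\{-1,1\}^D$ that is
proportional to $w_D(\sigma)^n\exp(h\sum_{x\in D}\sigma_x)$ on the
configurations with $\sigma=\tau$ on $D\setminus\Lambda$, and zero otherwise.
Its marginal on $\Lambda$ converges to that of $\mu_\Lambda^\tau$ as
$D\uparrow V$. By Lemma \ref{lrep}(i), $\mu_{\Lambda,D}^\tau$ is the
distribution of $\sigma$ under the probability measure $\BP$ that gives
$(\sigma,S_1,\omega_1,\dots,S_n,\omega_n)$ a weight proportional to
\begin{align}\label{ejoint}
\I\{\sigma=\tau\text{ on }D\setminus\Lambda\}\,
\exp\bigg(h\sum_{x\in D}\sigma_x\bigg)
\prod_{j=1}^nq_D(S_j,\omega_j)\,\I_{\omega_j}(\sigma).
\end{align}
An edge is \emph{open} if it belongs to some $\omega_j$. Almost surely,
$\sigma$ is constant on each open cluster. Let $\cC$ be the set of vertices
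that have spin $-1$ and whose open cluster meets $D\setminus\Lambda$. In
particular, $\cC$ contains all $x\in D\setminus\Lambda$ with $\tau_x=-1$.

The next lemma uses the growth condition. The point is that the factors $q_D$
do not depend on $\sigma$, so that flipping an open cluster changes only the
field term.

\begin{lemma}\label{lcluster}
There is an $r_0$, depending only on $G$, $\beta$ and $h$, such that
$\BP(y\in\cC)\le e^{-hr/2}$ whenever $r\ge r_0$ and
$B(\{y\},r)\subset\Lambda$.
\end{lemma}
\begin{proof}
Let $\mathrm h(\theta):=-\theta\log\theta-(1-\theta)\log(1-\theta)$, and
choose $\theta\in(0,1/2)$ with
\begin{align}\label{etheta}
n\Delta\big(\theta\log3+\mathrm h(\theta)\big)\le h.
\end{align}
Choose $r_0$ such that $\gamma(r)\le(1-\theta)^{-r/2}$ for all $r\ge r_0$.

Consider a configuration of positive probability with $y\in\cC$. Let $O_k$ be
the set of vertices that can be reached from $y$ along at most $k$ open edges.
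The sets $O_0,\dots,O_r$ are strictly increasing, lie in
$B(\{y\},r)\subset\Lambda$, and carry spin $-1$. There is a $k\in(r/2,r]$ with
$|O_k\setminus O_{k-1}|\le\theta|O_k|$, since otherwise
$|O_r|>(1-\theta)^{-r/2}\ge\gamma(r)$. Take the smallest such $k$, and put
$O:=O_k$ and $m:=|O|>r/2$.

An open edge with exactly one endpoint in $O$ has this endpoint in
$O_k\setminus O_{k-1}$. So there are at most $\theta n\Delta m$ pairs $(j,e)$
such that $e\in\omega_j$ and $e$ has exactly one endpoint in $O$. For each of
these pairs we remove $e$ from $\omega_j$. Then we change all spins in $O$ to
$1$. The new configuration satisfies all constraints in \eqref{ejoint}. By
Lemma \ref{lrep}(ii), its probability is at least
$e^{2hm}3^{-\theta n\Delta m}$ times that of the original one.

In the new configuration, $O$ is exactly the open cluster of $y$. Hence the
original configuration is determined by the new one together with the set of
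removed pairs. This set consists of at most $\theta n\Delta m$ out of at most
$n\Delta m$ candidates, which leaves at most $e^{n\Delta m\,\mathrm h(\theta)}$
possibilities. By \eqref{etheta}, the total probability of all configurations
that are mapped to a given one is at most $e^{-hm}\le e^{-hr/2}$ times the
probability of the latter. Summing over the images gives the assertion.
\end{proof}

We now describe what is left after exploring $\cC$. Let $A\subset V$ be finite
and $r\in\N$. A function $v$ on $\{-1,1\}^{D'}$, with $D'$ finite, is called
\emph{$(A,r)$-regular} if
\begin{align}\label{eregular}
v(\sigma)=\I_{\omega_0}(\sigma)\prod_{x\in\Pi}\I\{\sigma_x=1\}
\prod_{j=1}^nw_{D_j}(\sigma),
\end{align}
where $B(A,r)\subset D_j\subset D'$ for all $j$, no edge of
$\omega_0\subset E(D')$ is contained in $B(A,r)$, and
$\Pi\subset D'\setminus B(A,r)$. We write $\nu_v$ for the distribution
proportional to $v(\sigma)\exp(h\sum_{x\in D'}\sigma_x)$.

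\begin{lemma}\label{lexplore}
There are $c_1,C_1>0$, depending only on $G$, $\beta$ and $h$, with the
following property. If $r\ge r_0$ and $B(A,3r+1)\subset\Lambda$, then the
marginal of $\mu_{\Lambda,D}^\tau$ on $A$ is a mixture of marginals of
distributions $\nu_v$ with $(A,r)$-regular $v$, apart from a part of mass at
most $C_1|A|e^{-c_1r}$.
\end{lemma}
\begin{proof}
For each layer $j$, let $U_j$ be the union of those connected components of
$S_j$ (as a subgraph of $G$) which meet $\cC$. Let $N_j$ consist of $\cC$,
$U_j$ and the neighbours of $U_j$ in $D$. Put $D_j:=D\setminus N_j$. Then
$S_j\cap N_j=U_j$, and no vertex of $U_j$ is adjacent to $D_j$.

We condition on $\cC$, on the sets $U_j$, and on the sets
$\omega_j\setminus E(D_j)$. Fix values $C^0$, $U_j^0$, $\omega_j^0$ that occur
with positive probability. They determine the sets $N_j$ and $D_j$. Up to a
null set, the conditioning event equals
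\begin{align}\label{eevent}
\big\{\sigma=-1\text{ on }C^0,\quad S_j\cap N_j=U_j^0\text{ and }
\omega_j\setminus E(D_j)=\omega_j^0\text{ for all $j$}\big\}.
\end{align}
Indeed, \eqref{eevent} prescribes the state, in every layer, of every edge
that meets $C^0$. So on this event $C^0$ is a union of open clusters which
meet $D\setminus\Lambda$, and it contains all vertices of $D\setminus\Lambda$
with spin $-1$. Thus $\cC=C^0$. The event also prescribes $S_j$ on $C^0$, on
$U_j^0$ and on the neighbours of $U_j^0$, which forces $U_j=U_j^0$.

On the event \eqref{eevent} we sum \eqref{ejoint} over $S_j\cap D_j$ and
$\omega_j\cap E(D_j)$. By Lemma \ref{lrep}(iii) and (i), layer $j$ contributes
a constant times $\I_{\omega_j^0}(\sigma)w_{D_j}(\sigma)$. No edge of
$\omega_j^0$ joins $C^0$ to its complement. Therefore the conditional
distribution of the spins in $D':=D\setminus C^0$ is $\nu_v$, where $v$ has
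the form \eqref{eregular} with
\begin{align*}
\Pi=D'\setminus\Lambda,\qquad\omega_0=\bigcup_{j=1}^n\omega_j^0\cap E(D').
\end{align*}
Every edge of $\omega_j^0$ meets $N_j$. So $v$ is $(A,r)$-regular as soon as
no $N_j$ meets $B(A,r)$.

Suppose that some $N_j$ meets $B(A,r)$. Then either $\cC$ meets $B(A,2r+1)$,
or $S_j$ contains a self-avoiding path of $r$ vertices that starts in
$B(A,r+1)$. By Lemma \ref{lrep}(ii), the conditional probability of
$x\in S_j$, given all other variables, is at most $1/(2\Delta)$. A given path
of $r$ vertices thus lies in $S_j$ with probability at most $(2\Delta)^{-r}$,
and at most $\Delta^r$ such paths start at a given vertex. Together with Lemma
\ref{lcluster}, this bounds the exceptional probability by
\begin{align*}
|A|\,\gamma(2r+1)\,e^{-hr/2}+n|A|\,\gamma(r+1)\,2^{-r}.
\end{align*}
Since $\gamma$ grows subexponentially, the assertion follows.
\end{proof}

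It remains to compare two regular systems. Here we use the results of Section
\ref{szero}.

\begin{lemma}\label{lcompare}
There are $c_2>0$ and $C_2\ge1$, depending only on $\Delta$, $\beta$ and $h$,
such that
\begin{align*}
\big|\nu_v(\sigma=1\text{ on }A)-\nu_{v'}(\sigma=1\text{ on }A)\big|
\le2C_2^{|A|}e^{-c_2r}
\end{align*}
for all finite $A$, all $r\in\N$ and all $(A,r)$-regular $v$ and $v'$.
\end{lemma}
\begin{proof}
Put $h_0:=\max\{h/2,h-1/4\}$, $z_*:=e^{-2h}$ and
\begin{align*}
\Omega:=\{0\}\cup\big\{z\in\C\setminus\{0\}:\log|z|<-2h_0-|\arg z|\big\},
\end{align*}
where $\arg z\in(-\pi,\pi]$. This is a bounded open set, star-shaped with
respect to $0$. It contains $z_*$, and $|z/z_*|\le e^{1/2}$ on $\Omega$. Each
$z\in\Omega\setminus\{0\}$ can be written as
\begin{align}\label{ehprime}
z=e^{-2h'},\qquad|\im h'|<\re h'-h_0.
\end{align}
Choose an integer $\ell\ge2$ with $e^{-\ell/2}\le\delta(h_0/(2n))$. We call
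$X\in\cX$ \emph{long} if $|X|>\ell$. We let the long terms depend on $z$ in
such a way that they vanish to high order at $z=0$. For this purpose put
$W^z_X:=b((z/z_*)^{|X|}-1)\Phi_X$ if $X$ is long, and $W_X^z:=0$ otherwise.
Since $\kappa=\kappa_0+1$ and $2b\le1$, we have for $z\in\Omega$ that
\begin{align}\label{etail}
\|W^z\|_{\kappa_0}\le2b\,e^{-\ell/2}\|\Phi\|_\kappa\le\delta(h_0/(2n)).
\end{align}
For $v$ as in \eqref{eregular} define
\begin{align*}
v_z(\sigma):=v(\sigma)\exp\bigg(\sum_{j=1}^n\sum_{X\subset D_j}W_X^z(\sigma)\bigg),
\qquad Y(z):=\sum_\sigma v_z(\sigma)\,z^{|\{x:\,\sigma_x=-1\}|}.
\end{align*}
Let $Y^A(z)$ be the same sum restricted to $\sigma=1$ on $A$, and put
$R_v:=Y^A/Y$. The functions $Y$ and $Y^A$ are entire, and $Y(0)=Y^A(0)>0$. As
$W^{z_*}=0$, we have $R_v(z_*)=\nu_v(\sigma=1\text{ on }A)$.

We first show that $R_v$ is holomorphic and bounded on $\Omega$. Let $z$ and
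$h'$ be as in \eqref{ehprime}. Up to a non-zero constant, the summand of
$Y(z)$ equals
\begin{align*}
v_z(\sigma)\exp\bigg(h'\sum_{x\in D'}\sigma_x\bigg)
=u(\sigma)\prod_{x\in A}e^{h_0\sigma_x/2}.
\end{align*}
Here $u$ is the product of the indicators in \eqref{eregular}, of the $n$
functions
\begin{align*}
w_{D_j}(\sigma)\exp\bigg(\frac{h_0}{2n}\sum_{x\in D_j}\sigma_x
+\sum_{X\subset D_j}W^z_X(\sigma)\bigg),
\end{align*}
and of factors $e^{(h'-s_x)\sigma_x}$, $x\in D'$, with $s_x\in[0,h_0]$. By
\eqref{ehprime}, \eqref{etail} and Lemmas \ref{lcone} and \ref{lpos}, we have
$u\in\cP$ and $Y(z)\ne0$. Writing $g:=g_{h_0/2}$, we obtain
\begin{align*}
|R_v(z)|^2=\frac{\sum_\psi u^\sharp(\psi)\prod_{x\in A}g(\psi_x)\I\{\psi_x=1\}}
{\sum_\psi u^\sharp(\psi)\prod_{x\in A}g(\psi_x)}.
\end{align*}
Every Fourier coefficient of $\xi\mapsto g(\xi)\I\{\xi=1\}$ equals
$e^{h_0}/4$. By \eqref{efourier}, this is at most $C_2^2$ times the
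corresponding coefficient of $g$, where $C_2:=(1-e^{-h_0})^{-1}$. Since the
coefficients of $u^\sharp$ are non-negative, it follows that
\begin{align}\label{ebound}
|R_v(z)|\le C_2^{|A|},\qquad z\in\Omega.
\end{align}

Next we show that the Taylor coefficients of $R_v$ at $0$, up to order
$k:=\lfloor r/\ell\rfloor$, are the same for all $(A,r)$-regular $v$.
Introduce a variable $z_x$ for each $x\in D'$. In $Y$ and $Y^A$, replace the
power of $z$ by $\prod_{x:\,\sigma_x=-1}z_x$. In the factor
$\exp(b(z/z_*)^{|X|}\Phi_X)$ of a long set $X$, replace $(z/z_*)^{|X|}$ by
$\prod_{x\in X}(z_x/z_*)$. All other factors of $v_z$ are called \emph{short}.
Each of them depends on the spins in a set of diameter at most $\ell$, and is
positive when these spins equal $1$.

Expand $\log(Y/Y(0))$ and $\log(Y^A/Y(0))$ in powers of the $z_x$ around the
origin. Consider a monomial whose variables are indexed by the non-empty set
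$M\subset D'$. Its coefficients do not change if we put $z_x=0$ for
$x\notin M$. Then only configurations with $\sigma=1$ outside $M$ contribute,
and only long sets $X\subset M$ remain. Split $M$ into \emph{blocks}, namely
the components obtained by linking vertices at distance at most $\ell$. Each
short factor and each remaining long set meets at most one block. So $Y/Y(0)$
and $Y^A/Y(0)$ factorize over the blocks, and both coefficients vanish unless
$M$ is a single block. The two coefficients agree if $M\cap A=\varnothing$. In
all cases they are determined by the short factors meeting $M$ and the long
sets contained in $M$.

Hence a monomial of degree at most $k$ can contribute to $\log(Y^A/Y)$ only if
$M\subset B(A,(k-1)\ell)$. Its coefficient then involves only factors
supported in $B(A,k\ell)\subset B(A,r)$. These factors are the same for all
$(A,r)$-regular $v$. Setting all $z_x$ equal to $z$ proves the claim on the
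Taylor coefficients.

Thus $R_v-R_{v'}$ has a zero of order at least $k+1>r/\ell$ at the origin. Let
$\phi$ be a conformal map from $\Omega$ onto the unit disc with $\phi(0)=0$.
By \eqref{ebound} and the Schwarz lemma,
\begin{align*}
|R_v(z_*)-R_{v'}(z_*)|\le2C_2^{|A|}\,|\phi(z_*)|^{r/\ell}.
\end{align*}
This is the assertion with $c_2:=-\ell^{-1}\log|\phi(z_*)|>0$.
\end{proof}

We can now assemble the proof of the main result.

\begin{proof}[Proof of Theorem \ref{t1}]
We first prove \eqref{emix} for $\beta\ge\beta_0$. Let $r\ge r_0$ and
$B(A,3r+1)\subset\Lambda$. An $(A,r)$-regular function is $(A',r)$-regular for
every $A'\subset A$. Hence Lemmas \ref{lexplore} and \ref{lcompare} give
\begin{align*}
\big|\mu_{\Lambda,D}^\tau(\sigma=1\text{ on }A')
-\mu_{\Lambda,D}^{\tau'}(\sigma=1\text{ on }A')\big|
\le2C_1|A|e^{-c_1r}+2C_2^{|A|}e^{-c_2r}.
\end{align*}
The bound is uniform in $D$, so we may let $D\uparrow V$. By
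inclusion--exclusion, the indicator of an event determined by the spins in $A$
is a signed sum of at most $4^{|A|}$ indicators of the form
$\I\{\sigma=1\text{ on }A'\}$. After adjusting the constants we obtain
\eqref{emix}.

Now let $\beta<\beta_0$. Changing the spin at $y\ne x$ changes the conditional
probability of $\sigma_x=1$ by at most
\begin{align*}
\Gamma_{xy}:=\beta\,\I\{xy\in E\}+\beta\sum_{X\ni x,y}\|\Phi_X\|_\infty.
\end{align*}
Put $\Gamma_{xx}:=0$. Since $\kappa\ge2$, we have
$\sum_y\Gamma_{xy}e^{\dist(x,y)}\le\beta(e\Delta+1)\le1/2$. Dobrushin's
comparison theorem \cite[Theorem 8.20]{Georgii11} bounds the left-hand side of
\eqref{emix} by
\begin{align*}
\sum_{x\in A}\sum_{y\notin\Lambda}\sum_{k\ge0}(\Gamma^k)_{xy}\le2|A|e^{-r}.
\end{align*}
So \eqref{emix} holds in this case as well.

Finally, let $\mu,\mu'\in\cG(\Phi,\beta,h)$, and let $F$ be determined by the
spins in a finite set $A$. Integrating \eqref{emix}, with $\Lambda=B(A,r)$,
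with respect to $\mathrm d\mu(\tau)\,\mathrm d\mu'(\tau')$ gives
$|\mu(F)-\mu'(F)|\le C^{|A|}e^{-cr}$. Letting $r\to\infty$ shows that
$\mu=\mu'$.
\end{proof}

\section{Comments and examples}\label{scomments}

We start with two classes of models on $\Z^d$ to which the results apply.

\begin{example}\rm
Add to the ferromagnet a coupling $J_2\sigma_x\sigma_y$ between second
neighbours, either diagonal or along an axis, and a coupling
$J_4\sigma_x\sigma_y\sigma_z\sigma_w$ on each plaquette. Assigning each pair
term to a path of three vertices gives an even interaction. If $|J_2|$ and
$|J_4|$ are below a constant depending only on $d$, then the Gibbs
distribution is unique and the pressure is analytic for all $\beta>0$ and
$h\ne0$. The signs are arbitrary, so the weakly frustrated $J_1$--$J_2$ and
ANNNI models are included. In particular, no line of first-order transitions
leaves the axis $h=0$, as it would at a tricritical point.
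\end{example}

\begin{example}\rm
At most $(e\Delta)^m$ connected sets of size $m$ contain a given vertex. Hence
our results cover every even interaction with
\begin{align*}
\|\Phi_X\|_\infty\le(2\Delta e^{\kappa+1})^{-|X|},\qquad X\in\cX.
\end{align*}
The functions $\Phi_X$ may be chosen at random, with any joint distribution.
For every realization of such a weak frustrating disorder, the Gibbs
distribution is unique at all temperatures and in all non-zero fields.
\end{example}

For a finite range and $\beta\ge\beta_0$, the sector in Theorem \ref{t2} can
be replaced by the half-plane. The proof combines \cite{Ruelle10} with a
splitting of the interaction into local pieces.

\begin{proposition}\label{pcircle}
Let $G=\Z^d$, $R\in\N$ and $Q:=\{0,\dots,R\}^d$. There is an $\varepsilon>0$,
depending only on $d$ and $R$, with the following property. Let $\Phi$ be
even with $\|\Phi\|_0\le\varepsilon$, and let $\Phi_X=0$ unless $X$ lies in a
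translate of $Q$. Let $\Lambda$ be a box that contains a translate of $Q$, and
let $\beta\ge\beta_0$. Then $Z_\Lambda(\beta,\mathbf h)\ne0$ whenever
$\re h_x>0$ for all $x\in\Lambda$.
\end{proposition}
\begin{proof}
To a real even weight $w$ we attach the polynomial
$\sum_\sigma w(\sigma)\prod_{x:\,\sigma_x=-1}z_x$. Call $w$ a \emph{Lee--Yang
weight} if this polynomial has no zero in the open unit polydisc. We use three
known facts. Ferromagnetic pair weights are Lee--Yang weights
\cite{LeeYang52}. Products of Lee--Yang weights are Lee--Yang weights
\cite[Proposition 2(c)]{Ruelle10}. Finally, $w$ is a Lee--Yang weight if the
polynomial obtained by setting one variable equal to $0$ has no zero in the
open unit polydisc \cite[Theorem 3]{Ruelle10}.

Consider a connected finite graph with coupling $J>0$ on each edge. We claim
that its polynomial does not vanish if $|z_x|\le1$ for all $x$ and $|z_y|<1$
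for some $y$. By Hurwitz's theorem, as a function of $z_y$ in the unit disc it
vanishes either nowhere or identically. At $z_y=0$ it is a positive multiple
of the product of the polynomials of the components left after deleting $y$,
with the variables at the neighbours of $y$ multiplied by $e^{-2J}$. Each
component contains such a neighbour, so the claim follows by induction on the
number of vertices.

In particular, the polynomial of $Q$ with one variable set to $0$ has no zero
in the \emph{closed} unit polydisc. By compactness there is an
$\varepsilon_1>0$ such that
\begin{align}\label{ecube}
\exp\bigg(\frac b{|Q|}\sum_{xy\in E(Q)}\sigma_x\sigma_y+f(\sigma)\bigg)
\end{align}
is a Lee--Yang weight for all $b\in[\beta_0,2\beta_0]$ and all real even $f$
with $\|f\|_\infty\le\varepsilon_1$. Put
$\varepsilon:=\varepsilon_1/(2\beta_0|Q|)$. Assign each $X\subset\Lambda$ with
$\Phi_X\ne0$ to a translate of $Q$ in $\Lambda$ that contains it. Each edge
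lies in at most $|Q|$ translates. Hence $w_\Lambda$ is a product of weights of
the form \eqref{ecube} and a ferromagnetic pair weight. So $w_\Lambda^n$ is a
Lee--Yang weight, and we conclude by putting $z_x=e^{-2h_x}$.
\end{proof}

\begin{remark}\rm
Two of our hypotheses cannot simply be dropped. If $\Phi$ is not even, it may
contain a small field, which moves the coexistence line away from $h=0$. If
$G$ is non-amenable, then already for $\Phi=0$ there are several Gibbs
distributions for some $h\ne0$; see \cite{JonSte99}. Theorem \ref{t2} remains
true on such graphs, which shows that Theorem \ref{t1} does not follow from
zero-freeness alone.
\end{remark}

\begin{remark}\rm
We have not tried to optimize $\kappa$. Exponential decay is essential for our
method, since each term $\Phi_X$ is absorbed by the couplings along a spanning
tree of $X$, at a cost exponential in $|X|$. We expect Theorem \ref{t1} to
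hold on $\Z^d$ also for small even perturbations with a sufficiently fast
polynomial decay, but we cannot prove this.
\end{remark}

\appendix

\section{A non-vanishing criterion for product measures}\label{sappendix}

\begin{proof}[Proof of Lemma \ref{lexp}]
We have $K_i\ge1$, so \eqref{esmall} implies $\|f_\alpha\|_\infty\le1$ and
$|e^{f_\alpha}-1|\le2\|f_\alpha\|_\infty$. Call a non-empty set $\cA$ of
indices $\alpha$ \emph{connected} if it is connected for the relation
$I_\alpha\cap I_{\alpha'}\ne\varnothing$. Put
\begin{align*}
I_\cA:=\bigcup_{\alpha\in\cA}I_\alpha,\qquad
m(\cA):=\int\prod_{\alpha\in\cA}(e^{f_\alpha}-1)\,\mathrm d\rho,\qquad
v_\alpha:=2\|f_\alpha\|_\infty\prod_{j\in I_\alpha}(2K_j).
\end{align*}
The coordinates outside $I_\cA$ integrate to $1$, so that
$2^{|I_\cA|}|m(\cA)|\le\prod_{\alpha\in\cA}v_\alpha$.

Let $t_k$ be the maximum over $i\in I$ of the sum of
$\prod_{\alpha\in\cA}v_\alpha$ over all connected $\cA$ with $|\cA|\le k$ and
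$i\in I_\cA$. Given such an $\cA$, remove an $\alpha$ with $i\in I_\alpha$.
The connected components of the rest have disjoint supports, and each support
meets $I_\alpha$. Therefore
\begin{align*}
t_{k+1}\le\max_{i\in I}\sum_{\alpha:\,i\in I_\alpha}v_\alpha(1+t_k)^{|I_\alpha|}.
\end{align*}
As $t_0=0$, induction and \eqref{esmall} give $t_k\le1/2$ for all $k$. Hence
\begin{align}\label{esum}
\sum_{\cA\text{ connected}:\,i\in I_\cA}2^{|I_\cA|}|m(\cA)|\le\frac12,
\qquad i\in I.
\end{align}

For $J\subset I$ put
$\Xi(J):=\int\exp(\sum_{\alpha:\,I_\alpha\subset J}f_\alpha)\,\mathrm d\rho$.
We write each $e^{f_\alpha}$ as $1+(e^{f_\alpha}-1)$, expand the product, and
single out the component whose support contains $i$. This gives, for $i\in J$,
\begin{align*}
\Xi(J)=\Xi(J\setminus\{i\})
+\sum_{\cA\text{ connected}:\,i\in I_\cA\subset J}m(\cA)\,\Xi(J\setminus I_\cA).
\end{align*}
We show by induction on $|J|$ that $\Xi(J)\ne0$ and
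\begin{align}\label{eratio}
\bigg|\frac{\Xi(J)}{\Xi(J\setminus\{i\})}-1\bigg|\le\frac12,\qquad i\in J.
\end{align}
We have $\Xi(\varnothing)=1$. The induction hypothesis yields
$|\Xi(J\setminus I_\cA)|\le2^{|I_\cA|}|\Xi(J\setminus\{i\})|$, so that
\eqref{eratio} follows from the recursion and \eqref{esum}. This proves (i).

The number $\Xi(I\setminus\{i\})$ does not depend on $\rho_i$. Hence
\eqref{eratio} with $J=I$ implies (iii). Finally, the integral in (ii) is
continuous in $s$, equals $1$ at $s=0$, and does not vanish on $[0,1]$ by (i).
If it is real, it is therefore positive at $s=1$.
\end{proof}

\end{document}
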